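# Superrigidity and automorphisms of the von Neumann algebras of 2–dimensional Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Artin group whose defining graph is connected, of large type and triangle-free, with no separating vertex or edge, is W\*-superrigid: it is determined among all countable groups by its von Neumann algebra. The same holds for its finite index subgroups. These II₁ factors have trivial fundamental group and determine the labelled defining graph, and we compute their outer automorphism groups. The proof shows that a von Neumann coupling induces a quantum automorphism of Crisp's graph of fixed sets, and then rebuilds the Deligne complex from it.

## Introduction and statement of results

Let $\Delta$ be a finite simplicial graph whose edges $e=\{s,t\}$ have integer labels $m_e\ge2$. The *Artin group* $G(\Delta)$ is generated by the vertices of $\Delta$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having $m_e$ letters. For a countable group $\Lambda$, let $L(\Lambda)$ be the von Neumann algebra generated by the left regular representation. A group $G$ is *W\*-superrigid* if $L(\Lambda)\cong L(G)$ forces $\Lambda\cong G$.

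We ask how much of an Artin group is remembered by its von Neumann algebra. Sometimes very little is. One has $L(\mathbb Z)\cong L(\mathbb Z^2)$, and an isomorphism of the nonabelian free group factors has recently been announced [OA].

**Definition (Inseparable CLTTF graph).** Following Crisp [Cr], we call $\Delta$ *CLTTF* if it is connected, has at least three vertices, has all labels at least 3, and contains no triangle. We call it *inseparable* if it remains connected after deleting any one vertex, and after deleting both endpoints of any one edge.

**Theorem 1.** *Let $\Delta$ be an inseparable CLTTF graph, $G_0$ a finite index subgroup of $G(\Delta)$, and $\Lambda$ any countable group. Write $u_g$ and $v_\lambda$ for the canonical unitaries of $L(G_0)$ and $L(\Lambda)$. For every $*$-isomorphism $\theta\colon L(G_0)\to L(\Lambda)$ there are a group isomorphism $\delta\colon G_0\to\Lambda$, a character $\chi\colon G_0\to\mathbb T$ and a unitary $w\in L(\Lambda)$ such that*
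$$\theta(u_g)=\chi(g)\,w\,v_{\delta(g)}\,w^*\qquad(g\in G_0).$$
*In particular $G_0$ is W\*-superrigid.*

The first W\*-superrigid groups were the generalised wreath products of Ioana, Popa and Vaes [IPV]. Later examples include amalgamated products [CI], wreath-like products with property (T) [CIOS], and graph products of the latter [CDD]. Von Neumann algebras of graph products are studied further in [HI], and the recovery of the free components of an Artin group is studied in [DHKT]. To our knowledge, no nontrivial Artin group was previously known to be W\*-superrigid.

**Theorem 2.** *Let $\Delta$ be an inseparable CLTTF graph, $G=G(\Delta)$, and $G_0<G$ a subgroup of finite index.*

*(i) If $\Lambda$ is torsion-free and $L(\Lambda)$ is isomorphic to the amplification $L(G_0)^t$, then $t=1$. In particular $L(G_0)$ has trivial fundamental group.*

*(ii) If $\Delta'$ is any CLTTF graph and $L(G(\Delta'))$ is stably isomorphic to $L(G)$, then $\Delta'\cong\Delta$ as labelled graphs.*

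*(iii) $\operatorname{Out}(L(G))\cong\mathbb T^k\rtimes(\mathbb Z/2\times\operatorname{Aut}(\Delta))$, where $k$ is the number of components of $\Delta$ after its even edges are removed.*

**Example (Circuits).** Every circuit of length at least 4 with labels at least 3 is inseparable. Thus
$$G=\langle a,b,c,d\mid aba=bab,\ bcb=cbc,\ cdc=dcd,\ dad=ada\rangle$$
is W\*-superrigid, and $\operatorname{Out}(L(G))$ is an extension of a group of order 16 by a circle.

The closest earlier results concern coarser or different equivalence relations. Crisp [Cr] classified the groups of inseparable CLTTF graphs up to commensurability. He computed their abstract commensurators under a further "vertex rigidity" condition on $\Delta$. Under a condition of the same kind, Horbez and Huang [HH] proved superrigidity for measure equivalence and deduced rigidity for the von Neumann algebras of *actions*; see also [HOV]. Those results say nothing about $L(G)$ itself. Theorem 1 also needs no vertex rigidity. It applies, for instance, to the complete bipartite graphs $K_{p,q}$ with $p\geq2$, $q\ge3$ and equal labels, where that condition fails.

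### Method

Crisp's idea is to recognise the cyclic subgroups with large centraliser, arrange their fixed sets into a graph $\Theta$, and recover the Deligne complex from $\Theta$ by means of its walls and vertex links. We carry this out with the von Neumann couplings of Ishan, Peterson and Ruth [IPR] in place of commensurators. A coupling does not permute the vertices of $\Theta$. It gives only a matrix of possibly noncommuting projections indexed by them (Section 4). Crisp's analysis of minimal circuits does not apply to such a matrix, and we replace it by an argument with functions that are locally constant on suitable regions of $\Theta$ (Sections 2, 5 and 6).

Several other ideas are borrowed. The passage through a self-coupling is due to Furman [Fu], and corresponds to the comultiplication in [IPV]. Its combination with a rigid graph is due to Kida [Ki]. Lemma 9 and Proposition 10 adapt the boundary arguments of Ozawa [Oz] and Sako [Sa], the transfer of asymptotically invariant functions in [IPR], and the control of normalisers in [IPP]. Quantum automorphisms with commuting adjacent rows were introduced by Bichon [Bi], and commutation is derived from a shortage of common neighbours by Schmidt [Sc].

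## 1 The Deligne complex $\mathbb D$ and the graph $\Theta$

From now on $\Delta$ is an inseparable CLTTF graph and $G=G(\Delta)$. Every vertex of $\Delta$ has valence at least 2. The group $G$ is exact [HH]. This also follows from [Dy], since $G$ is an iterated amalgam of cyclic groups and the two-generator Artin groups $G(e)$, $e$ an edge.

**The complex $\mathbb D$.** The vertices of $\mathbb D$ are the elements $g\in G$ (*rank* 0), the cosets $g\langle s\rangle$ (*rank* 1) and the cosets $gG(e)$ (*rank* 2). For each $g$ and each edge $e=\{s,t\}$ there is a square with corners $g,\ g\langle s\rangle,\ gG(e),\ g\langle t\rangle$. This square complex is CAT(0) [CD]. The squares at the vertex $1$ form a convex subcomplex $K$, whose translates $gK$ we call *chambers*.

Let $\mathbb F$ be the subgraph spanned by the vertices of ranks 1 and 2. Its edges have infinite cyclic stabilisers, and points outside $\mathbb F$ have trivial stabilisers. A chamber containing a rank 1 vertex contains all edges of $\mathbb F$ at that vertex.

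We recall the following from [Cr, Lemmas 8, 9 and 12]. All nontrivial powers of a generator $s$ have the same fixed set $F_s$, a convex subtree of $\mathbb F$. Its translates are the *standard trees*. Each rank 1 vertex lies, with all edges of $\mathbb F$ at it, in exactly one standard tree, and two standard trees share at most one vertex. Let $z_e$ generate the centre of $G(e)$. Its nontrivial powers fix only the vertex $G(e)$. The fixed set of any nontrivial element is empty, a rank 2 vertex, or a standard tree.

**The graph $\Theta$.** Let $\mathcal V$ be the set of rank 2 vertices and $\mathcal F$ the set of standard trees. The connected bipartite graph $\Theta$ has vertex set $\mathcal V\sqcup\mathcal F$, with $V$ joined to $F$ when $V\in F$. We write $d$ for its metric. The vertices $G(e)$ and $F_s$ span a copy $\widehat\Delta$ of the barycentric subdivision of $\Delta$.

Put $c_X=gz_eg^{-1}$ if $X=gG(e)$, and $c_X=gsg^{-1}$ if $X=gF_s$. The stabiliser $G_X$ centralises $c_X$ and contains a nonabelian free group. For $n\ne0$, the element $c_X^n$ fixes $Y\in\Theta$ if and only if $d(X,Y)\le1$.

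**Lemma 3.** *Let $X\neq X'$ be vertices of $\Theta$.*

*(i) $X$ is the only vertex with finite $G_X$-orbit.*

*(ii) If $X,X'$ are adjacent, they are the only vertices with finite orbit under $G_X\cap G_{X'}$. Otherwise this group fixes infinitely many vertices.*

*(iii) If $X,X'\in\mathcal V$, then $G_X\cap G_{X'}$ is $\langle c_F\rangle$ when both lie on $F$, and is trivial when they lie on no common standard tree. For $F\ne F'$ we have $\langle c_F\rangle\cap\langle c_{F'}\rangle=1$.*

*Proof.* A vertex with finite $\langle c_Y\rangle$-orbit is equal or adjacent to $Y$. Now $G_X$ contains $c_Y$ whenever $d(X,Y)\le1$, and $\Theta$ has no triangles and no vertices of valence 1. This gives (i) and the first half of (ii). If $X,X'$ are not adjacent, then $G_X\cap G_{X'}$ fixes the distinct vertices $c_X^nX'$. Part (iii) follows from the description of fixed sets. ∎

An element centralised by a finite index subgroup of $G$ commutes with a power of each $c_X$. It therefore fixes all of $\Theta$, and is trivial by (iii). Hence $L(G_0)$ is a II₁ factor for each finite index subgroup $G_0$.

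**Vertex links.** Let $V\in\mathcal V$ correspond to an edge with label $m$, and let $L_V$ be its link in $\mathbb D$. The vertices of $L_V$ are the edges of $\mathbb F$ at $V$. We call them *directions*. A vertex $V_1\in\mathcal V$ is *behind* the direction $a$ if $V$ and $V_1$ lie on a standard tree and the segment $[V,V_1]$ begins with $a$.

Sending each direction to the standard tree containing it gives a graph morphism $L_V\to M_V$, where $M_V$ is the image graph. By [Cr, Lemma 39] and its proof, $L_V$ is connected of girth $2m$, the morphism is a covering, and $M_V$ is the planar dual of the $m$-valent tree. Thus $M_V$ consists of $m$-gons (*faces*) glued along edges in the pattern of a tree. We shall use these properties.

* **(M1)** The neighbours of a vertex $x$ form a sequence $(x_n)_{n\in\mathbb Z}$, shifted by $c_x$. For $i<k<j$, each path from $x_i$ to $x_j$ avoiding $x$ passes through $x_k$. The shortest path from $x_i$ to $x_{i+1}$ avoiding $x$ is unique. It runs around a face and has length $m-2$.
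* **(M2)** Consequently, two vertices have at most two common neighbours, and $x_i,x_j$ have a common neighbour other than $x$ only if $|i-j|\le2$.
* **(M3)** If $V,\tilde V$ have the same label, a vertex of $M_V$ and two consecutive neighbours of it can be sent to any such triple in $M_{\tilde V}$ by a unique isomorphism.

Adjacent directions lie in different standard trees. It follows that a standard tree containing a rank 1 vertex $r$ of a chamber meets that chamber exactly in the star of $r$ in $\mathbb F$.

## 2 Walls and geodesics in $\Theta$

The edges dual to a wall $W$ of $\mathbb D$ raise the rank by adjoining one and the same generator, the *type* of $W$. Distinct walls of the same type are disjoint. Let $W^+$ be the side containing the endpoints of higher rank and $W^-$ the other side. The side of the carrier of $W$ lying in $W^+$ is a convex tree $\partial W^+\subset\mathbb F$. We use three standard facts about CAT(0) square complexes.

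* **(W1)** If a convex subcomplex contains a vertex $v$ and is crossed by the wall dual to an edge at $v$, then it contains that edge.
* **(W2)** If the walls dual to two edges at $v$ cross, the edges span a square. Otherwise their sides not containing $v$ are disjoint.
* **(W3)** Two walls that cross the same convex subtree do not cross each other.

**Lemma 4.** *Let $W_1,W,W_2$ be disjoint walls, with $W$ separating the other two. The group $H$ stabilising all three is cyclic.*

*Proof.* One of $W_1,W_2$, call it $W'$, lies in $W^+$. The projection of its carrier to $\partial W^+$ is an $H$-invariant subtree $T$, whose edges are dual to walls crossing both $W$ and $W'$.

Suppose two edges of $T$, dual to $W_a$ and $W_b$, meet at $V\in\mathcal V$. Choose a wall $W''$, dual to an edge at $V$, that equals $W'$ or separates $V$ from $W'$. Then $W''\ne W$, and $W''$ crosses both $W_a$ and $W_b$. By (W2), the walls $W,W_a,W'',W_b$ give a 4-circuit in $L_V$, which is impossible.

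So $T$ has diameter at most 2, and $H$ fixes a point of $W$. This point is not a vertex of $\mathbb D$, so its stabiliser is cyclic. ∎

A path in $\Theta$ with both ends in $\mathcal V$ is *realised* in $\mathbb F$ by joining successive rank 2 vertices inside the tree between them. We need the following statement [Cr, Lemma 18(i)], which underlies Crisp's theorem on minimal circuits.

> If the realisation of a path $A$ is a nontrivial geodesic of $\mathbb D$, and every wall that it crosses is crossed by the realisation of a path $B$, then $A$ is no longer than $B$.

The *initial direction* of a geodesic $V=X_0,X_1,\dots,X_n$ of $\Theta$, with $V\in\mathcal V$ and $n\ge2$, is the direction at $V$ that $X_2$ is behind.

**Lemma 5.** *Let $W$ be the wall dual to the initial direction of such a geodesic. Then $X_n\subset W^-$. Consequently, the initial directions of all geodesics from $V$ to a given vertex $Z$ lie on one edge of $L_V$. If $V,Z\in g\widehat\Delta$, these directions lie in $gK$.*

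*Proof.* By convexity of $X_1$ we have $X_2\in W^-$. Suppose $j\geq3$ is least with $X_j\not\subset W^-$. Then $X_j$ is a tree crossing $W$, so it contains some $V'\in\mathcal V\cap\partial W^+$. Also $V'\ne V$, since $d(V,X_j)\geq3$.

The segment $[V,V']\subset\partial W^+$ realises a path $A$ in $\Theta$. Each wall that it crosses also crosses $W$, and so by (W3) crosses neither $X_1$ nor $X_j$. Such a wall separates $V$ from $V'$, so it is crossed by the realisation of $(X_2,\dots,X_{j-1})$. Hence $A$ has length at most $j-3$, and $d(V,X_j)\le j-2$. This is a contradiction.

The walls dual to two initial directions both separate $V$ from $Z$. By (W2) the directions are equal or adjacent in the bipartite graph $L_V$. If $V,Z\in g\widehat\Delta$, these walls cross $gK$, and (W1) applies. ∎

For $X,Z\in\Theta$, let $\Pi(X,Z)$ be the set of neighbours of $X$ that lie on geodesics from $X$ to $Z$. For $F,F'$ adjacent in $M_V$, put
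$$\Omega(V,F,F')=\{Z\in\Theta: d(V,Z)\ge2,\ \Pi(V,Z)\subset\{F,F'\}\}.$$
Suppose $V,F,F'\in g\widehat\Delta$. The graph $g\widehat\Delta\setminus\{V,F,F'\}$ is connected because $\Delta$ is inseparable, and it lies in $\Omega(V,F,F')$ by Lemma 5.

Call two distinct vertices of $\mathcal V$ *contiguous* if they have a common neighbour in $\mathbb F$.

**Lemma 6.** *(i) Distinct trees $F,F'$ through $V$ are adjacent in $M_V$ if and only if $\Pi(V,Z)=\{F,F'\}$ for some $Z$.*

*(ii) If $F\in\mathcal F$ and $\Pi(F,Z)=\{V,V'\}$ with $V\ne V'$, then $V,V'$ are contiguous.*

*Proof.* (i) Sufficiency follows from Lemma 5. Conversely, the connected graph $g\widehat\Delta\setminus\{V,F,F'\}$ contains vertices $Z$ with $\Pi(V,Z)=\{F\}$ and with $\Pi(V,Z)=\{F'\}$. At the two ends of any of its edges, one of the sets $\Pi(V,\cdot)$ contains the other. So the value $\{F,F'\}$ occurs.

(ii) Suppose $V''\in\mathcal V$ lies strictly between $V$ and $V'$ in $F$. Then $d(V'',Z)=d(F,Z)+1$. So there are geodesics from $V''$ to $Z$ through $V$ and through $V'$. Their initial directions are distinct and lie in the same tree, contrary to Lemma 5. ∎

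We can therefore define a graph $M_X$ for every $X\in\Theta$, in terms of $\Theta$ alone. Its vertices are the neighbours of $X$, and its edges are the two-element sets of the form $\Pi(X,Z)$.

**Lemma 7.** *Let $F,F'$ be adjacent in $M_V$, and put $\Omega=\Omega(V,F,F')$.*

*(i) For $Z\in\Omega$, a unique edge $f(Z)$ of $L_V$ above $\{F,F'\}$ contains the initial directions of all geodesics from $V$ to $Z$. The function $f$ is constant along edges of $\Omega$.*

*(ii) If $\{a,a'\}$ is an edge of $L_V$ above $\{F,F'\}$, then all vertices behind $a$ or $a'$ lie in one connected component of $\Omega$.*

*Proof.* Part (i) follows from Lemma 5, since $L_V\to M_V$ is a covering and a geodesic to the nearer end of an edge extends to the farther end.

For (ii), let $gK$ be the chamber containing the square spanned by $a$ and $a'$, and say $a\subset F$. The connected set $g\widehat\Delta\setminus\{V,F,F'\}$ contains the vertices behind $a$ or $a'$ that are contiguous to $V$. Now let $r\in F$ be a rank 1 vertex not adjacent to $V$, and let $hK$ be a chamber containing $r$. The graph $h\widehat\Delta\setminus\{F\}$ is connected and contains all rank 2 neighbours of $r$. It suffices to show that it lies in $\Omega$, since the same argument applies to $F'$.

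Let $V_1$ be the last rank 2 vertex of $[V,r]$. It is the projection of $V$ to $hK$, and $V_1\neq V$. So every convex subcomplex containing $V$ and meeting $hK$ contains $[V,V_1]$. In particular $d(V,Z)\ge2$ for $Z\in h\widehat\Delta\setminus\{F\}$.

Suppose a geodesic from $V$ to such a $Z$ has an initial direction outside $F$, dual to a wall $W$. By (W1), $W$ does not cross $F$. So it separates $r$ from $Z$, and crosses $hK$. Its carrier therefore contains $[V,V_1]$. Thus $W$ is dual to a direction $b$ at $V_1$ that is adjacent to the last edge of $[V,V_1]$. By (W1), $b$ lies in $hK$, so $b$ is also adjacent to the edge $[V_1,r]$. Then $b$ has two neighbours above $F$, which is impossible in the covering $L_{V_1}\to M_{V_1}$. ∎

## 3 Couplings

Let countable groups $\Gamma$ and $\Lambda$ have commuting actions $\alpha$ and $\beta$ on a von Neumann algebra $\mathcal B$, preserving a faithful normal semifinite trace $\operatorname{Tr}$. A *fundamental domain* for a group is a projection whose translates are orthogonal with sum 1. If both groups have fundamental domains of finite trace, $\mathcal B$ is a *coupling* [IPR]. For the moment we assume only that $\Lambda$ has one, say $p$.

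Each subgroup $N<\Lambda$ has a fundamental domain, a sum of translates of $p$. If $q,q'$ are two fundamental domains for $N$, and $x$ is in the fixed algebra $\mathcal B^N$, then
$$\|xq\|_2^2=\sum_{n\in N}\|\beta_n(q')xq\|_2^2=\sum_{n\in N}\|q'x\beta_n^{-1}(q)\|_2^2=\|q'x\|_2^2 .$$
So $\operatorname{Tr}_N(x)=\operatorname{Tr}(qxq)$ is a faithful normal trace on $\mathcal B^N$. It is independent of $q$, and hence $\alpha$-invariant. The trace $\tau=\operatorname{Tr}_\Lambda$ is finite.

Call a positive $x\in\mathcal B^N$ *$N$-bounded* if $\sum_{\lambda\in\Lambda/N}\beta_\lambda(x)$ is bounded. Then $\operatorname{Tr}_N(x)$ is finite, being the value of $\tau$ on this sum. If $x$ is $N$-bounded and $y$ is $N'$-bounded, then $x^{1/2}yx^{1/2}$ is $(N\cap N')$-bounded. To see this, sum first over $N/(N\cap N')$.

**Lemma 8.** *Let $H<\Gamma$ and $N<\Lambda$, and let $z\in\mathcal B^{H\times N}$ be positive with $\operatorname{Tr}_N(z)<\infty$. Let $(y_i)$ be an $H$-equivariant family of positive elements of $\mathcal B^N$, indexed by an $H$-set, with $\sum y_i\le1$. Then $zy_i=0$ whenever the orbit $Hi$ is infinite.*

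*Proof.* The function $i\mapsto\operatorname{Tr}_N(z^{1/2}y_iz^{1/2})$ is summable and $H$-invariant. ∎

In a coupling we may take $N=1$, and for $(y_i)$ the translates of a fundamental domain for $H$. So an infinite subgroup of $\Gamma$, or of $\Lambda$, fixes no nonzero positive element of finite trace.

**Lemma 9.** *Let $\mathcal B$ be a coupling with $\Lambda$ exact, and let $B<\Gamma$ contain a nonabelian free group. Then every $\Lambda$-equivariant positive map $\Phi\colon\ell^\infty(\Lambda)\to\mathcal B^B$ is zero.*

*Proof.* Put $z=\Phi(1)\in\mathcal B^{B\times\Lambda}$. Let $\mathcal B$ act on $L^2(\mathcal B)$ by left multiplication. Write $\rho(x)$ for right multiplication by $x$, and $U_b,U_\lambda$ for the unitaries induced by $\alpha_b,\beta_\lambda$. The C\*-algebra $\mathcal D$ generated by $\rho(\mathcal B)$ and the $U_b$, $b\in B$, commutes with $\mathcal B^B$ and is normalised by the $U_\lambda$.

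Hence $f\otimes x\mapsto\Phi(f)x$ is an equivariant completely positive map on $\ell^\infty(\Lambda)\otimes\mathcal D$, and it extends to the full crossed product by $\Lambda$. By exactness this is also the reduced crossed product [BO, Theorems 4.3.4 and 5.1.7]. By Fell's absorption principle, every finite sum $T=\sum x_\lambda U_\lambda$ with $x_\lambda\in\mathcal D$ satisfies
$$\|zT\|\le\|z\|\,\|\widetilde T\|,\qquad\text{where }\widetilde T=\sum x_\lambda U_\lambda\otimes v_\lambda\text{ acts on }L^2(\mathcal B)\otimes\ell^2(\Lambda).\tag{1}$$

Take $b_1,\dots,b_n\in B$ generating a free group of rank $n$, and put $q_i=\alpha_{b_i}(p)$. The vectors $p$ and $q_i$ define the same functional $\tau$ on $\mathcal B^\Lambda$. So a partial isometry commuting with $\mathcal B^\Lambda$ takes $q_i$ to $p$. The commutant of $\mathcal B^\Lambda$ is generated by $\rho(\mathcal B)$ and the $U_\lambda$. By Kaplansky's theorem, given $\varepsilon>0$ there are contractions $T_i$, each a finite sum of terms $\rho(x)U_\lambda$, with $\|T_iq_i-p\|_2<\varepsilon$. For $T=\sum_iT_iU_{b_i}$ we get
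$$\operatorname{Re}\langle zTp,p\rangle\ge n\big(\tau(z)-\varepsilon\|z\|\|p\|_2\big).\tag{2}$$

The unitary $\sum_\lambda\beta_\lambda(p)\otimes v_\lambda$ conjugates $T_i\otimes1$ to $\widetilde T_i$, so $\widetilde T_i$ is a contraction. A fundamental domain for the free group gives mutually orthogonal projections $e_i^\pm\in\mathcal B$ with $\alpha_{b_i}(1-e_i^-)=e_i^+$. The projections $E_i^\pm=\sum_\lambda\beta_\lambda(e_i^\pm)\otimes1_{\{\lambda\}}$ are mutually orthogonal and commute with each $\widetilde T_j$. Therefore
$$\widetilde T=\sum_iE_i^+\widetilde T_i(U_{b_i}\otimes1)+\sum_i\widetilde T_i(U_{b_i}\otimes1)E_i^-,$$
and each of the two sums has norm at most $\sqrt n$. Now (1) and (2) give $n\tau(z)\le2\sqrt n\,\|z\|\operatorname{Tr}(p)$. As $n$ is arbitrary, $z=0$. ∎

## 4 Self-couplings and the graph $\Theta$

A *partition of unity* is a family of projections with sum 1. A *magic unitary* is a matrix $P(x,y)$ of projections, indexed by countable sets, whose rows and columns are partitions of unity. Let $\mathsf R$ be a relation defined on both index sets. We say that $P$ *preserves* $\mathsf R$ if
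$$P(x,y)P(x',y')\ne0\ \Longrightarrow\ (x\mathsf Rx'\Leftrightarrow y\mathsf Ry').$$
A magic unitary between the vertex sets of two graphs is *admissible* if it preserves adjacency and the rows of adjacent vertices commute. The transpose of an admissible magic unitary is admissible.

In this section $\mathcal B$ is a coupling of $G$, acting by $\alpha$, with $G$, acting by $\beta$. We prove the analogue of [Cr, Proposition 13].

**Proposition 10.** *For each $X\in\Theta$ there are positive elements $x(Y)$, $Y\in\Theta$, fixed by $\alpha(G_X)$, with $\sum_Yx(Y)=1$ and $\beta_gx(Y)=x(gY)$.*

*Proof.* Let $A=\langle c_X\rangle$ and $B=G_X$ act through $\alpha$. For a fundamental domain $q$ of $\beta$ and $f\in\ell^\infty(G)$, put $\iota_q(f)=\sum_gf(g)\beta_g(q)$. Fix one such domain $p$. Let $\Psi$ be the pointwise weak\* limit of $n^{-1}\sum_{j=1}^n\alpha_{c_X}^j\circ\iota_p$ along a free ultrafilter. This is a unital positive $\beta$-equivariant map $\ell^\infty(G)\to\mathcal B^A$. Write $f^t(g)=f(gt)$.

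*Step 1. If $(f_n)$ is bounded and $\|f_n-f_n^t\|_\infty\to0$ for every $t\in G$, then $\alpha_b\Psi(f_n)-\Psi(f_n)\to0$ weak\* for every $b\in B$.*

Put $q=\alpha_b(p)$. Since $b$ commutes with $A$, the element $\Psi(f)-\alpha_b\Psi(f)$ is a limit of averages of the elements $\alpha_a(\iota_p(f)-\iota_q(f))$, $a\in A$. Consider the $\beta$-invariant contractions $k_t=\sum_g\beta_g(p)\beta_{gt}(q)$. They satisfy $k_t\iota_q(f)=\iota_p(f^t)k_t$. For a finite set $S\subset G$ put $k=1-\sum_{t\in S}k_t$. Then
$$\iota_p(f)-\iota_q(f)=\sum_{t\in S}\iota_p(f-f^t)k_t+\iota_p(f)k-k\,\iota_q(f).$$
Moreover $\tau(kk^*)=\|p(1-\sum_{t\in S}\beta_t(q))\|_2^2$ tends to 0 as $S$ exhausts $G$.

The vectors $\eta=\beta_g(p)y$, with $g\in G$ and $y\in\mathcal B$, span a dense subspace of $L^2(\mathcal B)$. For such a vector, both $\|\alpha_a(k)\eta\|_2$ and $\|\alpha_a(k^*)\eta\|_2$ are at most $\|y\|\tau(kk^*)^{1/2}$. So after applying $\alpha_a$, the last two terms above have small matrix coefficients on these vectors, uniformly in $a$ and in $f=f_n$. For fixed $S$, the first term tends to 0 in norm. This proves Step 1.

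Let $|g|$ be the number of walls separating the vertices $1$ and $g$.

*Step 2. $\Psi(1_{\{|g|\le n\}})$ increases to $1$.*

Put $\varphi_n(g)=\min(1,\max(0,|g|/n-1))$ and $\Psi_\infty(f)=\lim_n\Psi(f\varphi_n)$. For $f\ge0$ the limit is monotone. The map $\Psi_\infty$ is positive and $\beta$-equivariant, and it kills functions that tend to 0 as $|g|\to\infty$. By Step 1, $\Psi_\infty(f)\in\mathcal B^B$ whenever $f-f^t$ is such a function for every $t$. We must show that $\Psi_\infty(1)=0$.

The walls of a given type are the edges of a tree on which $G$ acts, and those separating $1$ from $g$ form a geodesic in it. Let $\mathcal I$ be the set of oriented segments of length 3 in these trees. Let $I(g)\subset\mathcal I$ consist of the segments along the geodesics from $1$ to $g$. Then $|I(g)|\to\infty$ as $|g|\to\infty$. For fixed $h$ and $t$, the symmetric difference of $I(hgt)$ and $hI(g)$ has bounded size.

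Stabilisers in $\mathcal I$ are cyclic by Lemma 4. Averaging over them gives a unital positive equivariant map $\ell^\infty(G)\to\ell^\infty(\mathcal I)$. Let $\hat f(g)$ be the average over $I(g)$ of the image of $f$, or 0 if $I(g)$ is empty. Then $f\mapsto\Psi_\infty(\hat f)$ is a positive equivariant map into $\mathcal B^B$. It vanishes by Lemma 9, so $\Psi_\infty(1)=0$.

*Step 3. There are positive $x_0(V)\in\mathcal B^A$, $V\in\mathcal V$, with sum $1$, forming a $\beta$-equivariant family.*

Let $\overline{\mathbb D}$ be the Roller compactification, that is, the closure of the vertex set in $\{\pm\}^{\text{walls}}$. It contains $G$ as the set of rank 0 vertices. So $\Psi$ defines an equivariant Borel measure on $\overline{\mathbb D}$ with positive values in $\mathcal B^A$. The points differing from the vertex $1$ in at most $n$ coordinates form a closed set of vertices. By Step 2, the measure is carried by the vertices. Push it forward by an equivariant map from the vertices to $\mathcal V$. Such a map exists because the stabiliser of each vertex of $K$ fixes a rank 2 vertex.

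*Step 4. Passage from $A$ to $B$.*

For $F\in\mathcal F$, let $z(F)$ be the join of the supports of all $A$-invariant $\langle c_F\rangle$-bounded elements. This family is $\beta$-equivariant. Each $z(F)$ is $B$-invariant, because $B$ centralises $A$. If $y,y'$ are such elements for $F\ne F'$, then $y^{1/2}y'y^{1/2}$ is $A$-invariant, and has finite trace by Lemma 3(iii). So it is zero. Thus the $z(F)$ are orthogonal, and their sum $z$ is invariant under $B$ and $\beta$.

Put $x(F)=z(F)$ and $x(V)=(1-z)x_0(V)(1-z)$. It remains to prove that $x(V)$ is $B$-invariant. Let $b\in B$ and $y(V)=\alpha_bx(V)$. For $V\ne V'$, the element $x(V)^{1/2}y(V')x(V)^{1/2}$ is $A$-invariant and $(G_V\cap G_{V'})$-bounded. By Lemma 3(iii) it is zero or supported under $z$. It is also supported under $1-z$. Hence $x(V)y(V')=0$. Summing over $V'$, and then over $V$, gives $x(V)=x(V)y(V)=y(V)$. ∎

The next lemma will be applied twice, so we state it more generally.

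**Lemma 11.** *Let $G$ and $\Lambda$ have commuting trace-preserving actions on a semifinite algebra, and let $\Lambda$ have a fundamental domain of finite trace. Let $P,P'$ be $(G\times\Lambda)$-equivariant magic unitaries, with rows indexed by $\Theta$ and columns indexed by $\Lambda$-sets. If $d(X,X')\le1$, then $P(X,i)$ commutes with $P'(X',j)$.*

*Proof.* Write $q=P(X,i)$, $q'=P'(X',j)$ and $z=qq'q$. Then $z$ is fixed by $G_X\cap G_{X'}$ and is $(\Lambda_i\cap\Lambda_j)$-bounded. By Lemmas 8 and 3, $zP'(X'',j)=0$ unless $X''\in\{X,X'\}$.

If $X=X'$, this gives $z=zq'$. So $(1-q')qq'q(1-q')=0$, whence $q'q=q'qq'$, and $q,q'$ commute. If $X\ne X'$, the case just treated gives $zP'(X,j)=qq'P'(X,j)q=0$. So again $z=zq'$, and we conclude as before. ∎

**Proposition 12.** *There is a unique family of positive elements $P(X,Y)\in\mathcal B$, with $X,Y\in\Theta$, such that $\alpha_g\beta_hP(X,Y)=P(gX,hY)$ and $\sum_YP(X,Y)=1$. It is an admissible magic unitary.*

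*Proof.* Proposition 10, applied to orbit representatives, gives such a family $x(X,Y)$. Exchanging the two actions gives an equivariant family $y(X,Y)$ with $\sum_Xy(X,Y)=1$.

By Lemmas 8 and 3(i), $x(X,Y)y(X',Y)=0$ for $X'\ne X$. Symmetrically, $x(X,Y')y(X,Y)=0$ for $Y'\ne Y$. Summing, we get
$$x(X,Y)=x(X,Y)y(X,Y)=y(X,Y).$$
This proves uniqueness and shows that $P=x$ is a magic unitary. Adjacent rows commute by Lemma 11.

Let $X,X'$ be adjacent, and suppose that the projection $z=P(X,Y)P(X',Y')$ is nonzero. Then $Y\neq Y'$. Let $Y''$ be fixed by $G_Y\cap G_{Y'}$. Lemma 8, applied to the column of $Y''$, gives $z=z(P(X,Y'')+P(X',Y''))$. This forces $Y''\in\{Y,Y'\}$. By Lemma 3(ii), $Y$ and $Y'$ are adjacent. The converse follows by symmetry. ∎

## 5 Quantum automorphisms and vertex links in $\Theta$

We first collect some formal properties of magic unitaries.

**Lemma 13.** *Let $P$ be a magic unitary.*

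*(i) The preserved relations are closed under complements, unions and composition. If $\mathsf R,\mathsf R'$ are preserved and $P(x,y)P(x',y')\ne0$, then the sets $\{x'':x\mathsf Rx''\mathsf R'x'\}$ and $\{y'':y\mathsf Ry''\mathsf R'y'\}$ have the same cardinality.*

*(ii) If $\mathsf R$ is preserved, then $\sum_{x':\,x\mathsf Rx'}P(x',y')=\sum_{y:\,y\mathsf Ry'}P(x,y)$.*

*(iii) Suppose $P$ preserves adjacency. Let $x_0,\dots,x_k$ be a walk and $q$ an operator with $P(x_k,y_k)q\ne0$. Then there is a walk $y_0,\dots,y_k$ with $P(x_i,y_i)q\ne0$ for all $i$.*

*(iv) Suppose $P$ is admissible. Let $C$ be a connected set of row indices, $\Omega$ a set of column indices, and $q$ a projection with $P(x,y)q=0$ for $x\in C$ and $y\notin\Omega$. If a function $f$ is constant along edges of $\Omega$, then for each value $i$ the operator $\sum_{f(y)=i}P(x,y)q$ is independent of $x\in C$.*

*Proof.* For (i), consider the products $P(x,y)P(x'',y'')P(x',y')$, with $x''$ and $y''$ in the two sets. Summing over $x''$ alone, or over $y''$ alone, gives $P(x,y)P(x',y')$. This proves the statement on cardinalities, and hence that on composition. The rest of (i) is immediate.

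In (ii), both sides equal $\sum P(x,y)P(x',y')$, taken over $x\mathsf Rx'$ and $y\mathsf Ry'$. For (iii), insert the row of $x_{k-1}$ in front of $q$ and use induction.

In (iv), let $x,x'\in C$ be adjacent. Their rows commute, so $P(x,y)P(x',y')q=0$ unless $y,y'$ are adjacent vertices of $\Omega$. The sums for $x$ and for $x'$ therefore both equal $\sum_{f(y)=f(y')=i}P(x,y)P(x',y')q$. ∎

In the rest of this section and in the next, $P$ is any admissible magic unitary from $\Theta$ to itself. By Lemma 13(i), it preserves distances and the numbers $|\Pi(X,Z)|$. The following is the analogue of [Cr, Propositions 40 and 41].

**Proposition 14.** *We have $P(X,Y)=0$ unless $X,Y$ both lie in $\mathcal V$ or both lie in $\mathcal F$. For each $V\in\mathcal V$ there is a partition of unity $U(\gamma)$, indexed by all isomorphisms $\gamma\colon M_V\to M_{\tilde V}$ with $\tilde V\in\mathcal V$, such that $U(\gamma)\le P(V,\tilde V)P(F,\gamma F)$ for every tree $F$ through $V$.*

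*Proof.* Fix $Y$ with $p=P(V,Y)\ne0$. For $x\in M_V$ and $y\in M_Y$, put $S(x,y)=pP(x,y)$. This is a magic unitary, with unit $p$.

*Step 1. $S$ preserves adjacency.* Suppose $\Pi(V,Z)=\{x,x'\}$ with $x\neq x'$, and $S(x,y)S(x',y')\ne0$. Choose $\tilde Z$ with $S(x,y)P(Z,\tilde Z)S(x',y')\ne0$. Then $|\Pi(Y,\tilde Z)|=2$, and the distinct vertices $y,y'$ are both closer to $\tilde Z$ than $Y$ is. So they are adjacent in $M_Y$. The converse is symmetric.

*Step 2. $S$ is admissible.* Let $y,y'$ be adjacent in $M_Y$, let $x\ne x''$, and put
$$J(w)=S(x'',y)S(w,y')S(x,y).$$
Then $\sum_wJ(w)=0$, and $J(w)=0$ unless $w$ is a common neighbour of $x$ and $x''$. We claim that $J=0$. By (M2), we may assume that there are exactly two common neighbours $x_i,x_j$, with $i<j$.

Let $\mathsf R$ be the relation of being distinct with at least two common neighbours. It is preserved by $S$, and $x_i\mathsf Rx_j$. By (M1) and (M2), there is a largest $k>0$ with $x_0\mathsf Rx_k$. The vertex $w=x_{j+k}$ is $\mathsf R$-related to $x_j$ but not to $x_i$. It is adjacent to $x$ but not to $x''$. Lemma 13(ii) gives
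$$J(x_j)=\sum_{y_1\mathsf Ry'}S(x'',y)S(w,y_1)S(x,y).$$
In a nonzero term, $y_1$ would be adjacent to $y$, and then $w$ would be adjacent to $x''$. So $J(x_j)=0$, and the claim follows.

Summing over $x''\neq x$ gives $(p-S(x,y))S(w,y')S(x,y)=0$. Hence $S(w,y')$ commutes with $S(x,y)$.

*Step 3. Paths avoiding a vertex.* Suppose $q=S(x,y)\ne0$. By Step 2, $qS$ restricts to a magic unitary between the neighbours of $x$ and those of $y$. In particular $y$ has infinitely many neighbours. If $S(x_i,y')S(x_j,y'')q\ne0$, apply Lemma 13(iii) to the operator $S(x_j,y'')q$. Each walk from $x_j$ to $x_i$ avoiding $x$ then gives a walk of the same length from $y''$ to $y'$ avoiding $y$.

Every pair $y',y''$ of neighbours of $y$ occurs in such a product. So all these neighbours lie in one component of $M_Y\setminus\{y\}$. If $Y\in\mathcal F$, Lemma 6(ii) shows that they are all contiguous to $y$ and behind one direction at $y$. There are only finitely many such vertices. Hence $Y=\tilde V\in\mathcal V$. Transposing $P$ completes the proof of the first assertion.

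The argument is now symmetric, so $qS$ preserves the distance between neighbours of $x$ measured in $M_V\setminus\{x\}$. This distance is $(m-2)|i-j|$. Thus $V$ and $\tilde V$ have the same label, and $qS$ preserves the distance $|i-j|$ on the two lines of neighbours.

*Step 4. The projections $U(\gamma)$.* Two distinct points of a line have at most one common neighbour in it. So for $y'\ne y'''$, at most one term of
$$\sum_{y''}S(x_0,y')S(x_1,y'')S(x_0,y''')q=0$$
can be nonzero. All terms therefore vanish, and the rows of $x_0$ and $x_1$ commute under $q$. By (M3), the projections
$$U(\gamma)=S(x,\gamma x)S(x_0,\gamma x_0)S(x_1,\gamma x_1)$$
have sum $p$.

Call $w$ *good* if $U(\gamma)\le S(w,\gamma w)$. Suppose that $w$ and two consecutive neighbours of $w$ are good. A point of a line is determined by its distances to two consecutive points, so all neighbours of $w$ are good by Step 3.

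Next let $w'$ lie on the face path between two consecutive neighbours of $w$, and suppose $S(w',y')U(\gamma)\ne0$. Apply Lemma 13(iii) to both halves of this path. We find that $y'$ occupies the same position on a walk of length $m-2$ that avoids $\gamma w$ and joins the images of the two neighbours. By (M1), $y'=\gamma w'$. So all vertices of faces at $w$ are good.

In particular, each neighbour of $w$ is good and has two consecutive good neighbours. Since $M_V$ is connected, every vertex is good. ∎

It follows that $P(F,\tilde F)=\sum_{\gamma F=\tilde F}U(\gamma)$ for $F\ni V$. Let $(x_n)$ be the neighbours of a vertex of $M_V$. Two different isomorphisms agree on at most three of the $x_n$. If their targets differ, this is because two rank 2 vertices lie on at most one standard tree. If their targets coincide, it follows from (M2) and (M3). Hence
$$U(\gamma)=\lim_{n\to\infty}P(x_n,\gamma x_n)\quad\text{strongly.}\tag{3}$$

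## 6 From $\Theta$ to the Deligne complex

We recover in turn the directions, the rank 1 vertices and the chambers of $\mathbb D$. For $V_1\in\mathcal V$ and a direction $\tilde a$, define the projection
$$E(V_1,\tilde a)=\sum_{Z\text{ behind }\tilde a}P(V_1,Z).$$

**Proposition 15.** *Let $a$ be a direction at $V$ in $F$, and $\tilde a$ a direction at $\tilde V$ in $\tilde F$. Then*
$$R(a,\tilde a)=E(V_1,\tilde a)P(V,\tilde V)P(F,\tilde F)$$
*is a projection, independent of the vertex $V_1$ behind $a$, and $\sum_{\tilde a}R(a,\tilde a)=1$.*

*The $U(\gamma)$ and the rows $R(a,\cdot)$, for all directions $a$ at $V$, generate an abelian von Neumann algebra $\mathcal C_V$. It is already generated by the $U(\gamma)$ and any one of these rows. If $a,a'$ are adjacent in $L_V$ and $R(a,\tilde a)R(a',\tilde a')\ne0$, then $\tilde a,\tilde a'$ are adjacent in $L_{\tilde V}$.*

*Proof.* Let $F'$ be any neighbour of $F$ in $M_V$, and $\tilde F'$ any neighbour of $\tilde F$ in $M_{\tilde V}$. Let $a'\subset F'$ and $\tilde a'\subset\tilde F'$ be the directions adjacent to $a$ and $\tilde a$. Put $q=P(F,\tilde F)P(F',\tilde F')$. By Proposition 14 this is a projection. It lies under $P(V,\tilde V)$, since $\tilde V$ is the only common neighbour of $\tilde F$ and $\tilde F'$ in $\Theta$.

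Membership of $Z$ in $\Omega(V,F,F')$ is determined by $|\Pi(V,Z)|$ and the distances from $Z$ to $V$, $F$ and $F'$. So if $Z\in\Omega(V,F,F')$ and $P(Z,\tilde Z)q\ne0$, then $\tilde Z\in\Omega(\tilde V,\tilde F,\tilde F')$. Apply Lemma 13(iv) to the component of Lemma 7(ii) and the function of Lemma 7(i), with value $\{\tilde a,\tilde a'\}$. For all $V_1$ behind $a$ and $V_1'$ behind $a'$, we obtain
$$E(V_1,\tilde a)\,q=E(V_1',\tilde a')\,q.\tag{4}$$

Call this operator $T$. The row of $V_1$ commutes with that of $F$, so $P(F,\tilde F)T=T$. Using $V_1'$ instead, $P(F',\tilde F')T=T$. Thus $qT=T$, which means that $E(V_1,\tilde a)$ commutes with $q$.

Summing over $\tilde F'$ shows that $R(a,\tilde a)$ is a projection independent of $V_1$. Summing $R(a,\tilde a)$ over the directions at $\tilde V$ in $\tilde F$ gives $P(V,\tilde V)P(F,\tilde F)$, so the row has sum 1.

If $\gamma$ has target $M_{\tilde V}$ and $\gamma F=\tilde F$, then $U(\gamma)$ is the product of two projections of the form $q$, for consecutive neighbours $F'$ of $F$. Every other $U(\gamma)$ is orthogonal to $R(a,\tilde a)$. So the row $R(a,\cdot)$ and the $U(\gamma)$ generate an abelian algebra.

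Finally, (4) says that $R(a,\tilde a)q=R(a',\tilde a')q$. This proves the statement on adjacency. It also shows that $a$ and $a'$ give the same abelian algebra, and $L_V$ is connected. ∎

**Lemma 16.** *Let $P'$ be a second admissible magic unitary in the same algebra, with associated algebras $\mathcal C'_V$. Suppose that the rows $P(X,\cdot)$ and $P'(X',\cdot)$ commute whenever $d(X,X')\le1$. Then $\mathcal C_V$ commutes with $\mathcal C_V'$.*

*Proof.* By (3), each $U(\gamma)$ commutes with each $U'(\gamma')$, and so with $P'(F,\cdot)$ for all $F\ni V$. If $a\subset F$, then $R(a,\cdot)$ is built from the rows of $V_1$, $V$ and $F$, so it also commutes with $P'(F,\cdot)$. Since $\mathcal C_V$ may be generated using any direction, it commutes with $P'(F,\cdot)$ for all $F\ni V$. By (3), it commutes with every $U'(\gamma')$. Symmetrically, $\mathcal C'_V$ commutes with every $U(\gamma)$.

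Now fix $a$ and $V_1$. Write $R(a,\tilde a)=Ep$ and $R'(a,\tilde b)=E'p'$ as in Proposition 15, so that $p$ is a sum of projections $U(\gamma)$ and $p'$ is a sum of projections $U'(\gamma')$. By the above, both $E$ and $E'$ commute with $pp'$. They commute with each other, as both come from the rows of $V_1$. Hence $Ep$ and $E'p'$ commute. ∎

Call two rank 1 vertices *opposite* if they are opposite corners of a square.

**Proposition 17.** *The restriction of $P$ to $\mathcal V$ extends to an admissible magic unitary on the graph $\mathbb F$ that preserves rank and opposition. The row of a rank 1 vertex adjacent to $V$ lies in $\mathcal C_V$.*

*Proof.* We first show that contiguity is preserved. Let $V,V'\in F$ be contiguous, and suppose $P(V,\tilde V)P(V',\tilde V')\ne0$. Then $\tilde V,\tilde V'$ lie on a tree $\tilde F$, and the product is unchanged by inserting $P(F,\tilde F)$ between its factors.

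Suppose some $\tilde V''\in\mathcal V$ lies strictly between $\tilde V$ and $\tilde V'$. Inserting its column, we find $V''\in F\setminus\{V,V'\}$ with
$$P(V,\tilde V)\,p\,P(V',\tilde V')\ne0,\qquad p=P(V'',\tilde V'')P(F,\tilde F).$$
The vertices $V,V'$ are behind the same direction $a$ at $V''$. The vertices $\tilde V,\tilde V'$ are behind different directions $\tilde a,\tilde a'$ at $\tilde V''$. By Proposition 15, the product equals
$$P(V,\tilde V)R(a,\tilde a)R(a,\tilde a')P(V',\tilde V')=0,$$
a contradiction. Transposing gives the converse.

Let $r,\tilde r$ be rank 1 vertices, and write $\sim$ for adjacency in $\mathbb F$. Choose distinct $V,V'\sim r$. Since contiguity is preserved,
$$\sum_{\tilde V\sim\tilde r}R([V,r],[\tilde V,\tilde r])=\sum_{\tilde V,\tilde V'\sim\tilde r}P(V',\tilde V')P(V,\tilde V).\tag{5}$$
The left side is a projection in $\mathcal C_V$, independent of $V'$. Being self-adjoint, the right side is symmetric in $V$ and $V'$. So (5) depends only on $r$ and $\tilde r$, and we call it $P(r,\tilde r)$. Its rows have sum 1.

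Sum (5) over all pairs $V\neq V'$ adjacent to $r$. The result is a positive multiple of $P(r,\tilde r)$. By symmetry, it is also a positive multiple of the projection constructed from the transpose of $P$. These two projections are therefore equal. So the columns have sum 1, and the construction is compatible with transposition.

Set the entries of mixed rank equal to zero. For $V\sim r$, the product $P(r,\tilde r)P(V,\tilde V)$ is $R([V,r],[\tilde V,\tilde r])$ if $\tilde V\sim\tilde r$, and zero otherwise. Together with transposition this gives admissibility. Preservation of opposition follows from the last statement of Proposition 15. ∎

**Proposition 18.** *There is a magic unitary $Q(h,g)$, indexed by $G\times G$, such that $Q(h,g)\in\mathcal C_V$ for every rank 2 vertex $V$ of $hK$. For any opposite vertices $r,r'\in hK$, it is given by*
$$Q(h,g)=\sum_{\tilde r,\tilde r'\in gK\text{ opposite}}P(r,\tilde r)P(r',\tilde r').\tag{6}$$

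*Proof.* Let $\ell$ be the path metric of the graph $\mathbb F$. A geodesic of $\mathbb F$ that crosses a wall from $W^+$ to $W^-$ never returns to $W^+$. Otherwise it could be shortened inside the convex tree $\partial W^+\subset\mathbb F$.

For a rank 1 vertex $r$, let $\Omega(r)$ be the set of vertices $y\in\mathbb F$ with $\ell(r,y)\ge2$ such that, in every geodesic $r,V,r',\dots,y$, the vertex $r'$ is opposite to $r$. By Proposition 17 and Lemma 13(i), the relation $y\in\Omega(r)$ is preserved by $P$.

Given such a geodesic, let $g$ be the rank 0 corner of the square containing $r,V,r'$. The edges $[g,r]$ and $[V,r']$ are dual to the same wall $W_g$, and $y\in W_g^-$ by the first paragraph. As $g$ varies over the rank 0 neighbours of $r$, the walls $W_g$ have the same type. So the sides $W_g^-$ are disjoint by (W2). Hence $f(y)=g$ is well defined on $\Omega(r)$, and it is constant along edges.

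Let $r=h\langle s\rangle$, and let $C$ be the graph $hK\cap\mathbb F$ with the closed star of $r$ removed. It is the barycentric subdivision of $\Delta\setminus\{s\}$, so it is connected. Take $y\in C$ and a geodesic $r,V,r',\dots,y$. The wall dual to $[V,r']$ separates $V$ from $y$, so it crosses $hK$. By (W1), $r'\in hK$, and so $r'$ is opposite to $r$. Thus $C\subset\Omega(r)$.

For $\tilde r\in gK$, apply Lemma 13(iv) to $C$, $\Omega(\tilde r)$ and $q=P(r,\tilde r)$. It shows that
$$\sum_{\tilde r'\in gK\text{ opposite to }\tilde r}P(r',\tilde r')P(r,\tilde r)$$
is the same for all $r'\in hK$ opposite to $r$. The rows of $r$ and $r'$ commute, as both lie in $\mathcal C_V$ for their common neighbour $V$. So the right side of (6) is a projection in $\mathcal C_V$, symmetric in $r$ and $r'$, and independent of $r'$. Since $\Delta$ is connected, it is independent of the pair $(r,r')$.

Each opposite pair lies in exactly one chamber, so the rows of $Q$ have sum 1. Averaging (6) over the opposite pairs of $hK$ gives a formula that is symmetric under transposition. So the columns have sum 1 as well. ∎

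No choices were made in these constructions. If $P$ comes from a self-coupling as in Proposition 12, then
$$\alpha_k\beta_lQ(h,g)=Q(kh,lg),\qquad\alpha_k\,\mathcal C_V=\mathcal C_{kV}.$$
In particular, $Q(1,1)$ is a fundamental domain for both actions.

## 7 Isomorphisms – Theorems 1 and 2

Let $G_0<G$ have finite index, and suppose that $L(\Lambda)\cong L(G_0)^t$. There is then a Hilbert space $\mathcal H$ on which $L(G_0)$ and $L(\Lambda)^{\rm op}$ act, each as the commutant of the other. Its dimensions over these factors are $\kappa$ and $1/\kappa$, with $\kappa\in\{t,t^{-1}\}$. In the situation of Theorem 1 we take $\mathcal H=\ell^2(\Lambda)$, with $G_0$ acting by $\theta(u_g)$ and $\Lambda$ by right translation. Then $\kappa=1$.

**The coupling.** Let $\mathcal R$ be the hyperfinite II₁ factor. Let $G_0$ and $\Lambda$ act on $B(\mathcal H)\bar\otimes\mathcal R$ by conjugation on the first factor. As a module over $L(G_0)\bar\otimes\mathcal R^{\rm op}$, the space $\mathcal H\otimes L^2(\mathcal R)$ has dimension $\kappa$. So it is isomorphic to $\ell^2(G_0)\otimes\mathcal K$, where $\mathcal K$ is an $\mathcal R$-module of dimension $\kappa$. This gives a fundamental domain of trace $\kappa$ for $G_0$, and likewise one of trace $1/\kappa$ for $\Lambda$.

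Inducing from $G_0$ to $G$ gives a coupling of $G$ and $\Lambda$,
$$\mathcal B=\mathcal B_1\bar\otimes\mathcal R,\qquad\mathcal B_1=\bigoplus_{G/G_0}B(\mathcal H),$$
in which $\Lambda$ preserves each summand. Let $p_G$ and $p_\Lambda$ be fundamental domains, with $\operatorname{Tr}(p_G)=\kappa$.

The algebra $(\mathcal B\bar\otimes\mathcal B)^\Lambda$ of diagonal invariants, with the trace $\operatorname{Tr}_\Lambda$, is a self-coupling of $G$. Indeed, $\sum_\lambda\beta_\lambda(p_G)\otimes\beta_\lambda(p_\Lambda)$ is a fundamental domain of finite trace for the first copy of $G$, and its flip is one for the second. Let $P$ and $\mathcal C_V$ be the associated objects, and put $Q=Q(1,1)$.

Let $\mathcal A_V\subset\mathcal B$ be the von Neumann algebra generated by the slices $(\mathrm{id}\otimes\omega)(x)$, for $x\in\mathcal C_V$ and $\omega\in\mathcal B_*$. Let $\mathcal A$ be generated by the slices of $Q$. These algebras are $\Lambda$-invariant, and $Q\in\mathcal A\bar\otimes\mathcal B$. Moreover,
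$$\alpha_g\mathcal A_V=\mathcal A_{gV},\qquad\mathcal A\subset\mathcal A_V\ \text{ for }V\in K.\tag{7}$$

**Lemma 19.** *Each $\mathcal A_V$ is an abelian subalgebra of $\mathcal B_1$. The algebra $\mathcal A$ is generated by minimal projections, each of trace at most $\kappa$.*

*Proof.* Conjugation by a unitary of $\mathcal R$ in the first leg is an automorphism of the self-coupling. By the uniqueness in Proposition 12, it fixes each entry of $P$. So $\mathcal A_V$ commutes with $\mathcal R$, and lies in $\mathcal B_1$.

On $(\mathcal B\bar\otimes\mathcal B\bar\otimes\mathcal B)^\Lambda$, let $G$ act on the first leg and $G\times G$ on the other two. The latter group has the fundamental domain $\sum_\lambda\beta_\lambda(p_\Lambda)\otimes\beta_\lambda(p_G)\otimes\beta_\lambda(p_G)$, of finite trace. Let $P_{12}$ and $P_{13}$ be the copies of $P$ in the indicated legs. By Lemma 11 they satisfy the hypothesis of Lemma 16. Thus $x_{12}$ commutes with $y_{13}$ for all $x,y\in\mathcal C_V$. Slicing the last two legs shows that $\mathcal A_V$ is abelian.

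Consider $y=(\mathrm{id}\otimes\operatorname{Tr}(p_\Lambda\,\cdot\,p_\Lambda))(Q)\in\mathcal A$. It is positive, and $\operatorname{Tr}(y)=\operatorname{Tr}_\Lambda(Q)$ is finite because $Q$ is a fundamental domain in a coupling. For a nonzero projection $f\in\mathcal A$ we have $Q(f\otimes1)\ne0$, since the translates of $Q$ under the second copy of $G$ have sum 1. So $f\beta_\lambda(y)\ne0$ for some $\lambda$. The elements $\beta_\lambda(y)\in\mathcal A$ are trace class operators. It follows that $\mathcal A$ is generated by minimal projections of finite rank.

If $f$ is one of them, then $Q(f\otimes1)=f\otimes q$ for a nonzero projection $q$. The translates of $Q$ under the first copy of $G$ are orthogonal, and hence so are the $\alpha_g(f)$. Therefore
$$\operatorname{Tr}(f)=\operatorname{Tr}_G\Big(\sum_g\alpha_g(f)\Big)\le\operatorname{Tr}_G(1)=\kappa.\qquad∎$$

### 7.1 Proof of Theorem 1

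Here $\kappa=1$. By Lemma 19, the minimal projections of $\mathcal A$ have rank one, so $\mathcal A$ is maximal abelian in $\mathcal B_1$. By (7), $\mathcal A=\mathcal A_V$ for every rank 2 vertex $V$ of $K$. Thus $\mathcal A$ is invariant under each $G(e)$, and hence under $G$.

Restrict to the summand of $\mathcal B_1$ indexed by the trivial coset. We obtain an orthonormal basis of $\ell^2(\Lambda)$ that is permuted, up to scalars, by both $G_0$ and $\Lambda$. Let $w$ be one of its vectors. By the proof of Lemma 19, the vectors $\theta(u_g)w$ are orthonormal. That is, the canonical trace of $\theta(u_g)ww^*$ is 1 for $g=1$ and 0 otherwise. Hence $ww^*=1$, and $w$ is a unitary of $L(\Lambda)$.

Both $(\theta(u_g)w)_{g\in G_0}$ and $(wv_\lambda)_{\lambda\in\Lambda}$ are therefore orthonormal bases, and each agrees up to scalars with the given basis. So
$$\theta(u_g)w=\chi(g)\,w\,v_{\delta(g)}$$
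for a bijection $\delta\colon G_0\to\Lambda$ and scalars $\chi(g)\in\mathbb T$. Since $g\mapsto w^*\theta(u_g)w$ is multiplicative, $\delta$ and $\chi$ are homomorphisms. ∎

### 7.2 Proof of Theorem 2

**(i)** Let $f$ be a minimal projection of $\mathcal A$. Its trace is a positive integer, so $\kappa\ge1$ by Lemma 19. The $\Lambda$-translates of $f$ are equal or orthogonal. Its stabiliser in $\Lambda$ is finite by the remark after Lemma 8, and is therefore trivial. So a nonzero component of $f$ in $B(\mathcal H)$ has orthogonal $\Lambda$-translates, which gives $1/\kappa\ge1$. Hence $t=1$. Taking $\Lambda=G_0$, which is torsion-free [CD], gives the statement on the fundamental group.

**(ii)** The group $G(\Delta')$ is torsion-free [CD]. By (i) and Theorem 1, it is isomorphic to $G$. By [Cr, Theorem 3(i)], $\Delta'\cong\Delta$.

**(iii)** By Theorem 1, the natural homomorphism
$$\operatorname{Hom}(G,\mathbb T)\rtimes\operatorname{Out}(G)\to\operatorname{Out}(L(G))$$
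is onto. Suppose $wu_gw^*=\chi(g)u_{\delta(g)}$ for all $g$. The absolute values of the Fourier coefficients of $w$ are invariant under $h\mapsto\delta(g)hg^{-1}$, so the support of $w$ consists of finite orbits. For $h,h'$ in the support, $h^{-1}h'$ is centralised by a finite index subgroup, so $h=h'$. Thus $\delta$ is inner and $\chi=1$, and the homomorphism is injective.

Finally, $\operatorname{Hom}(G,\mathbb T)\cong\mathbb T^k$, and $\operatorname{Out}(G)\cong\mathbb Z/2\times\operatorname{Aut}(\Delta)$ by [Cr, Theorem 2 and the first example following it]. ∎

**Remark.** The argument does not cover graphs with triangles or with labels equal to 2, for which the wall and link arguments would have to be replaced. Nor does it cover graphs with a separating vertex or edge. For those, one side of the splitting may be conjugated by any unitary of $L(\langle s\rangle)$ or $L(\langle z_e\rangle)$. A description of the isomorphisms would have to include these analogues of Crisp's Dehn twists.
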